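\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\def \CA{{\mathcal A}}
\def \CG{{\mathcal G}}
\def \Ga{\Gamma}
\def \ga{\gamma}
\def \eps{\varepsilon}
\def \ph{\varphi}
\def \R{{\mathbb R}}
\def \Z{{\mathbb Z}}
\def \sys{\operatorname{sys}}
\def \arccosh{\operatorname{arccosh}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\pagestyle{myheadings} \markright{ENTROPY AND SYSTOLE}

\title{The optimal entropy-systole inequality for surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:}
On a closed orientable surface of genus $g\ge 2$, the supremum of volume entropy times systole over all Riemannian metrics is shown to be $2\arccosh(2g-1)$.
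The same upper bound holds for filling geodesic currents.
For weighted graphs of first Betti number $b$ the optimal constant is $2\log b$.

\tableofcontents

\newpage
\section*{Introduction}

The volume entropy $h$ of a closed Riemannian manifold is the exponential growth rate of the volume of balls in its universal covering.
In nonpositive curvature it equals the topological entropy of the geodesic flow \cite{Man}.
The systole $\sys$ is the length of a shortest noncontractible loop.
The product of the two is invariant under scaling, and Katok asked whether it is bounded on a given closed surface.
Sabourau \cite{Sab} proved that it is.
This leaves the problem of finding the optimal constant
$$
C_g=\sup\ h\cdot\sys,
$$
where the supremum is taken over all Riemannian metrics on the closed orientable surface of genus $g\ge 2$.
Hyperbolic metrics have entropy one, so the surfaces of Buser and Sarnak \cite{BuS} give $C_g\ge\frac43\log g-O(1)$ for infinitely many $g$.

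Related inequalities have been studied by several authors.
Martone and Zhang \cite{MZ} bound the product for geodesic currents, and hence for Hitchin and maximal representations, by a constant which is exponential in the genus and which they point out is not sharp.
Katz and Sabourau \cite{KS} and Li and Su \cite{LS} give bounds for the entropy which also involve the area.
For a weighted graph of first Betti number $b$, Balacheff \cite{Bal} proved $h\cdot\sys\le 2\log(8b^3-1)$.

We prove that in every genus $g\ge 2$,
$$
C_g=2\arccosh(2g-1).
$$
So the inequality $\cosh(\sys/2)\le 2g-1$, which for a hyperbolic surface says that an embedded disc has less area than the surface, holds for every metric of entropy one, and in this generality it cannot be improved.
For graphs we obtain the optimal inequality $h\cdot\sys\le 2\log b$.

The case of graphs is short and is treated first, as it shows the principle.
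One picks a point where the Poincar\'e series is maximal and distributes its terms among $b$ other points, gaining a factor $e^{h\sys/2}$ on the way.
On a surface the $b$ points are replaced by centers of the $4g-2$ triangles of a triangulation with one vertex.
To have such centers, we replace the metric by a system of curves which can be redrawn inside a triangle.
The gain then depends on the triangulation and on the direction.
We construct a random triangulation for which the mean gain is the same in almost all directions and at least $\sys/2$, up to an arbitrarily small error.
A theorem of Schrijver finally leads back to Riemannian metrics.

\section{Weighted graphs}

\begin{definition}
Let a group $\Ga$ act freely, isometrically and with finite quotient on a connected graph $Y$ whose edges have positive lengths.
Fix $o\in Y$ and let $N(R)$ be the number of $\ga\in\Ga$ with $d(o,\ga o)\le R$.
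The \emph{entropy} is
$$
h=\lim_{R\to\infty}\frac1R\log N(R).
$$
For a finite connected weighted graph $X$ one takes for $Y$ the universal covering, and $\sys(X)$ is the length of a shortest cycle.
\end{definition}

\begin{lemma}\label{div}
If $h>0$, then $\sum_{\ga}e^{-\sigma d(o,\ga o)}\to\infty$ as $\sigma\downarrow h$.
\end{lemma}

\begin{proof}
If every point is within $D$ of $\Ga o$, then $N(R+R')\le N(R+D)N(R'+D)$.
So $R\mapsto N(R+2D)$ is submultiplicative and therefore at least $e^{hR}$.
The series equals $\sigma\int_0^\infty N(R)e^{-\sigma R}\,dR$.
\end{proof}

\begin{theorem}\label{graphs}
A finite connected weighted graph $X$ of first Betti number $b\ge 2$ satisfies
$$
h(X)\sys(X)\le 2\log b.
$$
\end{theorem}

\begin{proof}
For $\sigma>h$ the series $\ph(y)=\sum_\ga e^{-\sigma d(y,\ga o)}$ defines a continuous function on $X$.
Let it attain its maximum $\Phi$ at $x$.
After subdividing, $x$ and the image of $o$ are vertices.
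Choose a spanning tree of shortest paths from $x$.
Each of the $b$ remaining edges closes a loop based at $x$, of length $2r_i\ge\sys$, whose midpoint $y_i$ lies on that edge.

A lift of the spanning tree contains exactly one point of $\Ga o$.
Every other point of $\Ga o$ lies beyond one of the $2b$ edges which leave the lift.
The half-trees beyond the two lifts of the $i$-th edge are translates of the two sides of a single lift.
Together they contribute $e^{-\sigma r_i}\ph(y_i)$ to $\ph(x)$.
Hence
$$
\Phi\le 1+\sum_{i=1}^be^{-\sigma r_i}\ph(y_i)\le 1+b\,e^{-\sigma\sys/2}\,\Phi .
$$
By Lemma \ref{div} we have $\Phi\to\infty$ as $\sigma\downarrow h$, so $b\,e^{-h\sys/2}\ge 1$.
\end{proof}

\begin{example}
Two vertices joined by $b+1$ edges of length one give equality for every $b$.
The incidence graph of a generalized $m$-gon of order $(q,q)$ has $h=\log q$, $\sys=2m$ and $b=q^m$, and gives equality as well.
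The theorem is a weighted relative of the Moore bound for irregular graphs \cite{AHL}.
\end{example}

\section{Wall systems}

From now on $M$ is a closed oriented surface of genus $g\ge2$ with universal covering $\tilde M$ and deck group $\Ga$.
We fix an auxiliary hyperbolic metric on $M$.

\begin{definition}
Let $W$ be a finite family of smooth closed curves on $M$ in general position.
Suppose that their lifts to $\tilde M$, called \emph{lines}, are properly embedded copies of $\R$ and that two lines meet at most once.
A component of the complement of the lines is a \emph{region}, and a \emph{point of $\tilde M$} will be understood to lie in a region.
Let $d(y,z)$ be the number of lines separating the points $y$ and $z$.
Fix a point $o$ and set
$$
s=s(W)=\inf_{\ga\ne1}\ \lim_{j\to\infty}\frac{d(o,\ga^jo)}j.
$$
We call $W$ a \emph{wall system} if $s>0$.
\end{definition}

Every noncontractible closed curve crosses a wall system at least $s$ times.
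So the regions are bounded, and their closures are embedded polygons.

\begin{lemma}\label{interval}
Let $Q$ be a region and $z$ a point outside $Q$.
The sides of $Q$ whose lines separate $z$ from $Q$ form a nonempty proper interval in the cyclic order of the sides.
\end{lemma}

\begin{proof}
Let $e_i$ be the sides in cyclic order, $L_i$ their lines, and $H_i$ the half-plane of $L_i$ not containing $Q$.
Let $k(z)$ be the number of $i$ with $z\in H_i\setminus H_{i+1}$.
Since consecutive lines cross exactly once, $L_i\setminus e_i$ consists of a ray in $H_{i+1}\setminus H_{i-1}$ and a ray in $H_{i-1}\setminus H_{i+1}$.
In particular the $L_i$ are distinct.
When $z$ crosses the first ray, no contribution to $k(z)$ changes.
When it crosses the second, the contributions of $i-1$ and $i$ are exchanged.
So $k$ is constant outside $Q$, and just outside a side it equals one.
\end{proof}

It follows that $d$ is the distance in the graph dual to the lines.
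We write $h=h(W)$ for the entropy of the action of $\Ga$ on this graph.
It is positive, since $\Ga$ has exponential growth.

\begin{definition}
An \emph{orientation} $\omega$ chooses a half-plane $\omega(L)$ for every line $L$.
The orientations form a compact space in the product topology.
A point of $\tilde M$ defines an orientation, which is isolated among those of points.
Let $\partial$ be the set of accumulation points of $\Ga o$.
It does not depend on $o$.

A \emph{position} is an orientation which differs from $o$ on finitely many lines.
It is \emph{consistent} if any two of its half-planes meet.
For positions $y,z$ and an orientation $\xi$ let
$$
\beta_\xi(y,z)=\#\{L: y(L)\ne z(L)=\xi(L)\}-\#\{L: z(L)\ne y(L)=\xi(L)\}.
$$
\end{definition}

The function $\beta_\xi(y,z)$ is continuous in $\xi$, and for three points one has $\beta_w(y,z)=d(y,w)-d(z,w)$.
Following Patterson and Sullivan \cite{Pat,Sul}, let $\mu_o$ be a weak limit, as $\sigma\downarrow h$, of the measures $\sum_\ga e^{-\sigma d(o,\ga o)}\delta_{\ga o}$ normalized to mass one.
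By Lemma \ref{div} it is supported on $\partial$.
For a position $y$ define $\mu_y$ by $d\mu_y(\xi)=e^{h\beta_\xi(o,y)}d\mu_o(\xi)$.
Then
\begin{equation}\label{conf}
d\mu_z(\xi)=e^{h\beta_\xi(y,z)}\,d\mu_y(\xi),\qquad \ga_*\mu_y=\mu_{\ga y}.
\end{equation}
The total mass $\ph(y)=\mu_y(\partial)$ is $\Ga$-invariant.
The first part of the next lemma is an instance of Sageev's cocompactness theorem \cite{Sag}, and the second is a form of Sullivan's shadow lemma.

\begin{lemma}\label{shadow}
There is a constant $C$ with the following properties.
\begin{enumerate}
\item[\rm(a)] One has $\ph(y)\le C$ for every consistent position $y$.
\item[\rm(b)] Let $y$ be a point, let $L_1,\dots,L_u$ be distinct lines, and let $E$ be the set of $\xi\in\partial$ with $\xi(L_i)\neq y(L_i)$ for all $i$.
Then $\mu_y(E)\le Ce^{-hu}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Every line is uniformly close to a hyperbolic geodesic.
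So each $y(L)$ lies in a closed convex set $K_L$ at uniformly bounded Hausdorff distance from it.
Any two of the $K_L$ meet.
As triangles are thin, any three of them meet after a uniform enlargement.
Since $y$ differs from $o$ on finitely many lines, a large closed ball meets all the sets $K_L\cap K_{L'}$.
By Helly's theorem the $K_L$ have a common element.
A point $z$ next to it differs from $y$ only on lines within bounded distance of $z$, and the number of these is bounded.
Now use (\ref{conf}) and the fact that $\ph$ takes finitely many values on points.

(b) Write $H_L$ for the half-plane of $L$ not containing $y$.
Let $F$ be the finite set of lines $L$ with $H_L\supset H_{L_i}$ for some $i$, and let $z$ be obtained from $y$ by reversing the choices on $F$.
Every $\xi\in E$ is a limit of points and hence agrees with $z$ on $F$.
Assume $E\ne\emptyset$.
Then $z(L)$ and $z(L')$ meet if $L,L'\in F$, and they meet in $y$ if $L,L'\notin F$.
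If $L\in F$, $L'\notin F$ and they were disjoint, then $H_{L'}\supset H_L$, so $L'\in F$.
Thus $z$ is consistent, and $C\ge\ph(z)\ge e^{h|F|}\mu_y(E)$.
\end{proof}

\begin{definition}\label{rearr}
Let $D\subset M$ be a closed disc with boundary in general position to $W$.
The curves of $W$ meet $D$ in embedded arcs which cross pairwise at most once.
A \emph{rearrangement} of $W$ replaces them by another such family of arcs, joining the same pairs of endpoints.
\end{definition}

Two such arcs cross if and only if their endpoints are linked.
So the lines and half-planes of the new system correspond equivariantly to the old ones, and the same pairs of lines cross.
Taking $o$ outside the lifts of $D$, one sees that the new system is a wall system with the same $s$, $h$, $\partial$ and consistent positions.
We keep the measures $\mu_y$.
What may change is the set of those positions which are points.
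Let
$$
\Phi=\sup\ph(y),
$$
where $y$ runs through the points of all systems obtained from $W$ by finitely many rearrangements.
Points are consistent, so $\Phi<\infty$ by Lemma \ref{shadow}.

\begin{lemma}\label{flow}
For each $\xi\in\partial$ there is a smooth vector field $V_\xi$ without zeros on $\tilde M$, which is transversal to every line $L$ and points into $\xi(L)$.
One can achieve that $\ga_*V_\xi=V_{\ga\xi}$ and that on a compact set $V_\xi$ depends on finitely many of the $\xi(L)$ only.
Every orbit of $V_\xi$ is properly embedded and crosses each line at most once.
\end{lemma}

\begin{proof}
Choose the field near the crossings and then extend it along the sides of the regions.
This is possible since the condition is convex and the crossings are transversal.
Lemma \ref{interval} holds for $\xi$, as $\xi$ is a limit of points.
So the field enters a region along one arc of its boundary and leaves it along the complementary arc.
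At the two corners between these arcs the orbit touches the region from outside.
The index along the boundary is therefore zero, and the field extends to the region without zeros.
We make these choices once for each $\Ga$-orbit of a crossing, side or region together with the values of $\xi$ on the lines meeting it.
The orbits are proper by the Poincar\'e--Bendixson theorem.
An orbit which has entered $\xi(L)$ cannot leave it.
\end{proof}

\section{Random triangulations}

Fix $x\in M\setminus W$ and give $S=M\setminus\{x\}$ a complete hyperbolic metric of finite area.
Let $\hat S$ be its universal covering and $P\subset\partial\hat S$ the set of cusp points.
The lifts of the curves of $W$ to $\hat S$ are called \emph{walls}.
A wall is an embedded line with two endpoints in $\partial\hat S\setminus P$.

\begin{definition}
An \emph{arc} is a simple geodesic of $S$ with both ends in the cusp, and a \emph{curve} is a simple closed geodesic.
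For an arc or a curve $c$ let $\ell(c)$ be the sum of its geometric intersection numbers in $S$ with the members of $W$.
A \emph{system} is a finite set of pairwise disjoint arcs and curves with positive integer multiplicities, which we draw as parallel strands.
Let $\CA$ be the set of all systems, including the empty one.
A \emph{triangulation} is a maximal set of disjoint arcs.
A system is \emph{full} if it contains a triangulation.
\end{definition}

There is only one cusp, so arcs and curves give noncontractible loops in $M$, and $\ell(c)\ge s$.
A triangulation has $n=6g-3$ edges and $4g-2$ triangles.
The three sides of a triangle are distinct edges, since a self-folded triangle requires two cusps.

\begin{lemma}\label{compare}
For every triangulation $T$ there is a constant $C$ such that a segment of a simple complete geodesic of $S$, which crosses the geodesic representatives of $W$ at most $u$ times, crosses $T$ at most $C(u+1)$ times.
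\end{lemma}

\begin{proof}
As $\ell>0$ on curves, these representatives cut $S$ into convex polygons, one of which contains the cusp.
A simple complete geodesic enters a fixed small cusp neighborhood only by running straight to the cusp, and there it does not cross $T$.
Outside this neighborhood its length between successive crossings with the representatives is bounded, and so is the number of crossings with $T$ per unit length.
\end{proof}

We use the usual normal coordinates, compare \cite{FST}.
For a system $A$ and an edge $e$ of $T$ let $a_e$ be the number of crossings of $A$ with $e$ if $e\notin A$, and minus the multiplicity of $e$ otherwise.
Apart from copies of the sides, the pieces of $A$ in a triangle either cut off a corner or join a corner to the opposite side.
The second kind occurs at one corner at most, and that corner is not cut off.
So the three crossing numbers determine the pieces, and $A\mapsto a=(a_e)\in\Z^n$ is injective.

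\begin{definition}
Fix $0<s'<s$.
Put $\delta(c)=\ell(c)-s'$ for an arc and $\delta(c)=\ell(c)$ for a curve, and extend $\ell$ and $\delta$ additively to systems.
For $0<t\le 1$ and $\mathcal B\subset\CA$ let
$$
w_t(\mathcal B)=\sum_{A\in\mathcal B}e^{-t\delta(A)}.
$$
\end{definition}

By Lemma \ref{compare} there is $\kappa>0$, depending on $T$, with $\delta(A)\ge \kappa|a|$.
Hence $w_t(\CA)=O(t^{-n})$, and only finitely many arcs have $\delta$ below a given bound.

\begin{lemma}\label{tight}
As $t\to0$, the systems which are not full have total weight $o(t^{-n})$.
\end{lemma}

\begin{proof}
For a set $F$ of disjoint arcs let $\mathcal B_F$ be the set of systems which contain $F$ and are not full.
We show $w_t(\mathcal B_F)=o(t^{-n})$ by descending induction on $|F|$.
If $|F|=n$, then $\mathcal B_F$ is empty.
Let $|F|<n$, choose a triangulation $T\supset F$ and numbers $K,\eps>0$, and divide $\mathcal B_F$ into three parts.

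The systems with $\delta(A)>K/t$ have weight at most $e^{-K/2}w_{t/2}(\CA)=O(e^{-K/2}t^{-n})$.

If $\delta(A)\le K/t$ and $A$ has more than $\eps/t$ arcs outside $F$, counted with multiplicity, then one of these has $\delta(c)\le K/\eps$.
So $A$ lies in one of finitely many sets $\mathcal B_{F\cup\{c\}}$, and this part has weight $o(t^{-n})$.

Finally suppose that $A$ has at most $\eps/t$ arcs outside $F$.
If an edge $e\in T\setminus F$ belongs to $A$, then $|a_e|\le\eps/t$.
Otherwise there is a triangle with a side outside $F$ and a corner which is not cut off by $A$.
Indeed, if $F\ne\emptyset$, take a triangle with sides both in and outside $F$, and a corner next to a side in $F$.
If $F=\emptyset$ and all corners were cut off, the innermost pieces would form a loop around the cusp, which $A$ does not contain.
Let $k_1,k_2$ be the crossing numbers of the sides at this corner and $k_3$ that of the third side.
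Only ends of arcs outside $F$ contribute to $k_3-k_1-k_2$, so $|k_3-k_1-k_2|\le2\eps/t$.
The crossing number of $e$ is $a_e$ for $e\notin F$ and zero for $e\in F$.
In all cases, then, $|f(a)|\le 2\eps/t$ for one of finitely many nonzero integral linear forms $f$.
Summing $e^{-t\kappa|a|}$ over these $a$ gives $O(\eps t^{-n}+t^{1-n})$.

So $\limsup_{t\to0}t^nw_t(\mathcal B_F)=O(e^{-K/2}+\eps)$ with an implied constant independent of $K$ and $\eps$.
\end{proof}

The full systems containing a given triangulation $T$ have weight $\prod_{e\in T}(e^{t\delta(e)}-1)^{-1}$.
After multiplication by $t^n$ this increases to $\prod_{e\in T}\delta(e)^{-1}$ as $t\downarrow0$.
Since $t^nw_t(\CA)$ is bounded, the sum
$$
\Lambda=\sum_T\prod_{e\in T}\frac1{\delta(e)}
$$
over all triangulations is finite, and
$$
p_T=\frac1\Lambda\prod_{e\in T}\frac1{\delta(e)}
$$
defines a probability distribution.
Products of this form, as Laplace transforms of cells of the arc complex, are familiar from \cite{Kon}.

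\begin{definition}
A \emph{direction} $\eta$ is a complete geodesic of $S$ which comes out of the cusp and does not end in it.
A lift of it joins a point $p\in P$ to a point of $\partial\hat S\setminus P$, which we also call $\eta$.
The direction starts in a corner of a triangulation $T$.
This means that there is a lifted triangle $pqq'$ such that the side $qq'$ separates $p$ from $\eta$.
Let $r_T(\eta)$ be the number of walls which separate $p$ from both $q$ and $q'$, so
$$
2r_T(\eta)=\ell(pq)+\ell(pq')-\ell(qq').
$$
\end{definition}

Let $\CA'$ be the set of systems containing at least one arc.
For $A\in\CA'$ the direction $\eta$ leaves the cusp between two neighboring ends of strands.
Join these two ends near the cusp and straighten the result.
Two arcs become one arc, or one arc becomes a curve.
We call the new system $J_\eta A$.
The proof of the next lemma uses the way McShane \cite{McS} sorts geodesics by their first self-intersection.

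\begin{lemma}\label{join}
Let $\eta$ be a direction which is not simple.
Then $J_\eta:\CA'\to\CA$ is injective and $\ell(A)-\ell(J_\eta A)$ is bounded.
There is a curve $c$ such that a system outside the image of $J_\eta$ neither crosses nor contains $c$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the initial segment of $\eta$ up to its first self-intersection.
It consists of a stem and a simple geodesic loop.
The stem lies on the side of the loop on which the angle exceeds $\pi$.
By the Gauss--Bonnet formula this side is not a punctured disc.
So the loop is homotopic to a curve $c$.
Let $\mathcal B$ be the set of systems which meet $\sigma$ or contain $c$.
A system outside $\mathcal B$ neither crosses nor contains $c$.
We define $I:\mathcal B\to\CA'$ as follows.
\begin{enumerate}
\item[(i)] If $\sigma$ meets $B$, pull the first strand it meets along $\sigma$ into the cusp.
\item[(ii)] Otherwise replace one copy of $c$ by the arc which follows the stem, runs around the loop and returns along the stem.
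\end{enumerate}
In both cases two neighboring ends are created, and joining them gives back $B$.
To conclude that $J_\eta IB=B$ we check that $\eta$ still lies between them after straightening.
If in (i) the lift of $\eta$ first meets a lifted arc $qq'$, the new arcs are $pq$ and $pq'$, and this is clear.
In the remaining cases the new arc has lifts from $p$ to $\ga p$ and $\ga^{-1}p$, where $\ga\in\pi_1(S)$ represents the curve which was replaced.
The lift of $\eta$ crosses the axis of $\ga$ in case (i) and its own $\ga$-translate in case (ii).
Neither is possible if $\eta$ lies in the interval from $\ga^{-1}p$ to $\ga p$ which contains $p$.
So $\eta$ lies between the new ends.

Next let $A\in\CA'$ and $B=J_\eta A$.
We show $B\in\mathcal B$ and $IB=A$.
If two arcs are joined, they and the new arc bound an ideal triangle, whose interior is embedded and disjoint from $B$.
The geodesic $\eta$ runs through it to the new arc, so (i) applies and returns $A$.
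If one arc is closed to a curve $c'$, the two bound an annulus with one spike, whose interior is embedded and disjoint from $B$.
The geodesic $\eta$ enters it through the spike.
As it is not simple, it does not spiral towards $c'$.
If it reaches $c'$, it does so without self-intersection, and (i) returns $A$.
Otherwise it winds around the annulus and meets itself before leaving through the arc.
Then $\sigma$ lies in the annulus, $c=c'$, and (ii) returns $A$.

So $J_\eta$ is a bijection onto $\mathcal B$ with inverse $I$.
Joining does not increase $\ell$, and $I$ increases $\ell$ by at most twice the number of crossings of $\sigma$ with the geodesic representatives of $W$.
\end{proof}

\begin{proposition}\label{mean}
There is a number $\rho\ge s'/2$ such that
$$
\sum_Tp_T\,r_T(\eta)\le\rho
$$
for every direction $\eta$, with equality if $\eta$ is not simple.
\end{proposition}

\begin{proof}
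Let $\eta$ be non-simple and put $\Delta(A)=\delta(A)-\delta(J_\eta A)$ for $A\in\CA'$.
This function is bounded, and it equals $2r_T(\eta)-s'$ if $A$ contains the triangulation $T$.
As $J_\eta$ is injective,
\begin{equation}\label{balance}
\sum_{A\in\CA'}e^{-t\delta(A)}\left(e^{t\Delta(A)}-1\right)
=w_t(\CA\setminus\CA')-w_t(\CA\setminus J_\eta\CA').
\end{equation}
Let $c$ be as in Lemma \ref{join} and let $\CA_c$ be the set of systems not crossing $c$.
None of these is full, and the multiplicity of $c$ in them is arbitrary.
So Lemma \ref{tight} gives
$$
w_t(\CA\setminus J_\eta\CA')\le\left(1-e^{-t\ell(c)}\right)w_t(\CA_c)=o(t^{1-n}).
$$
Multiply (\ref{balance}) by $t^{n-1}$ and let $t\to0$.
By Lemma \ref{tight} only full systems contribute on the left, and dominated convergence gives
$$
\Lambda\sum_Tp_T\left(2r_T(\eta)-s'\right)=\lim_{t\to0}t^{n-1}w_t(\CA\setminus\CA').
$$
The right hand side is nonnegative and does not involve $\eta$.
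This defines $\rho$ and proves the equality.

Non-simple directions are dense, since those asymptotic to a fixed non-simple closed geodesic are.
Each $r_T$ is nonnegative and locally constant on the set of directions.
The inequality for all $\eta$ follows from Fatou's lemma.
\end{proof}

\section{The inequality for wall systems}

We keep the point $x$.
Let $y\in\tilde M$ be a lift of $x$ and let $\xi\in\partial$.
The orbit of $V_\xi$ through $y$ may contain other lifts of $x$.
We avoid them by small detours inside their regions, deviating to the left of the orbit after $y$ and to the right before $y$.
Call the resulting path $\lambda(y,\xi)$.
It crosses each line $L$ at most once, and then into $\xi(L)$.

For $y\neq y'$ the paths $\lambda(y,\xi)$ and $\lambda(y',\xi)$ can be made disjoint by small deformations which cross no lift of $x$.
This is clear if the orbits are different.
If $y$ precedes $y'$ on the same orbit, take a thin strip around it, with the left side counted positive.
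Draw the paths as graphs of functions $f>f'$ which change sign from minus to plus at $y$ and $y'$ respectively.

The surface $\hat S$ covers $\tilde M$ minus the lifts of $x$.
Lift the forward or the backward half of $\lambda(y,\xi)$ to a path in $\hat S$ starting at a cusp point.
For any triangulation, the union of the lifted triangles with a given vertex has bounded image in $\tilde M$, so the path eventually leaves this union for good.
It therefore converges to a point of $\partial\hat S\setminus P$, which is not affected by the above deformations.
We obtain two directions $\eta^+(y,\xi)$ and $\eta^-(y,\xi)$.
By Lemma \ref{flow} they are measurable in $\xi$ and invariant under the diagonal action of $\Ga$.

\begin{definition}
Let $\nu^\pm$ be the image of $\mu_y$ under $\xi\mapsto\eta^\pm(y,\xi)$.
These measures on the set of directions do not depend on the lift $y$.
Their total mass is $\ph(y)$, which we write as $\ph(x)$.
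\end{definition}

\begin{lemma}\label{nonsimple}
The simple directions form a $\nu^+$-null set.
\end{lemma}

\begin{proof}
We use the counting argument of Birman and Series \cite{BiS}.
Fix a triangulation and follow a simple direction up to its $u$-th crossing with an edge.
In $\hat S$ this segment runs from $p$ to a lifted edge $qq'$.
Its combinatorial type is determined by the numbers of its pieces of each kind in the triangles and by the place of its endpoint among the crossings.
So up to deck transformations the number of possible triples $(p,q,q')$ is bounded by a polynomial in $u$.

By Lemma \ref{compare} the segment crosses the geodesic representatives of at least $u/C-1$ walls, and only boundedly many of them cross $qq'$.
So at least $u/C-C'$ walls separate $p$ from both $q$ and $q'$.
If $\eta^+(y,\xi)$ lies beyond $qq'$, the lifted forward half of $\lambda(y,\xi)$ crosses all these walls.
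They then project to distinct lines, on each of which $\xi$ differs from $y$.
By Lemma \ref{shadow} the directions beyond $qq'$ have $\nu^+$-measure $O(e^{-hu/C})$.
Sum over the triples and let $u\to\infty$.
\end{proof}

\begin{lemma}\label{centers}
For every triangulation $T$,
$$
\int_{\{r_T>0\}}e^{hr_T}\,d\nu^++\int e^{-hr_T}\,d\nu^-\le(4g-2)\,\Phi.
$$
\end{lemma}

\begin{proof}
Draw $T$ on $M$, in its isotopy class relative to $x$ and in general position, with as few crossings with $W$ as possible.
The pieces of $W$ in a triangle are embedded and cross pairwise at most once.
Suppose that a piece has both ends on one side.
Every piece crossing it has an end between these two, so pushing the side across it would save at least two crossings.
Hence every piece cuts off a corner.
A wall then runs through the lifted triangles without turning back.
So in a lifted triangle the pieces cutting off a corner belong exactly to the walls separating that vertex from the other two.

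Fix a triangle and a lift of it to $\tilde M$ with vertices $y_1,y_2,y_3$.
These are distinct lifts of $x$.
Let $r_i$ be the number of pieces cutting off the $i$-th corner.
It is the value of $r_T$ on that corner.

We first construct a center.
Take a closed disc which nearly fills the triangle.
Each piece cuts off an interval of its boundary circle, on the side of its corner.
No two of these intervals cover the circle, as some corner is cut off by neither piece.
In a thin collar of the circle, replace the piece over an interval by the graph of a small multiple of the distance to the ends of that interval, using the same multiple for all pieces and smoothing the corners.
Two such graphs cross once if their endpoints are linked, and otherwise not at all.
This is a rearrangement, after which the middle $m$ of the disc is cut off by no piece.
We have $\ph(m)\le\Phi$.

The number $\beta_\xi(y_i,m)$ is the algebraic number of crossings of a path from $y_i$ to $m$ with the lines, a crossing into $\xi(L)$ being positive.
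Take the path inside the triangle.
Each of the $r_i$ pieces of the $i$-th corner contributes $\pm1$, and the other pieces contribute zero.
So $\beta_\xi(y_i,m)\ge-r_i$ for all $\xi$.
Let $E_i^\pm$ be the set of $\xi$ for which $\eta^\pm(y_i,\xi)$ starts in the $i$-th corner, with the exception that $E_i^+=\emptyset$ if $r_i=0$.
For $\xi\in E_i^+$ the lifted forward half of $\lambda(y_i,\xi)$ crosses the walls of all $r_i$ pieces, going away from the vertex.
So all signs are positive and $\beta_\xi(y_i,m)=r_i$.

The six sets $E_i^\pm$ are pairwise disjoint.
If $\xi\in E_i^+\cap E_i^-$, then $r_i>0$ and both halves of $\lambda(y_i,\xi)$ cross the same line, which is impossible.
Suppose that $\xi$ lies in two of the sets with indices $i\ne j$, and lift the triangle to $\hat S$.
Then halves of $\lambda(y_i,\xi)$ and $\lambda(y_j,\xi)$ lift to paths which start at two of its vertices and end beyond the respective opposite sides.
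Their endpoints are linked, so they cannot be made disjoint, a contradiction.

Now (\ref{conf}) gives
$$
\Phi\ge\ph(m)\ge\sum_{i=1}^3\left(e^{hr_i}\mu_{y_i}(E_i^+)+e^{-hr_i}\mu_{y_i}(E_i^-)\right).
$$
The right hand side is the contribution of the three corners to the two integrals.
Sum over the $4g-2$ triangles.
\end{proof}

\begin{theorem}\label{walls}
Every wall system $W$ on $M$ satisfies
$$
\cosh\frac{h(W)\,s(W)}2\le 2g-1.
$$
\end{theorem}

\begin{proof}
Let $0<\eps<1$ and $0<s'<s$.
After finitely many rearrangements we can choose $x$ with $\ph(x)\ge(1-\eps)\Phi$.
Let $p_T$ and $\rho\ge s'/2$ be as in Proposition \ref{mean}.
It suffices to show $(1-\eps)\cosh(h\rho)\le2g-1$.
This is trivial if $h\rho<1$, so assume $h\rho\ge1$.

The tangent $e^{h\rho}(1+h(r-\rho))$ lies below $e^{hr}$, and at $r=0$ it is not positive.
For a non-simple direction $\eta$, Proposition \ref{mean} therefore gives
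$$
\sum_{T:\,r_T(\eta)>0}p_T\,e^{hr_T(\eta)}\ge\sum_Tp_T\,e^{h\rho}\bigl(1+h(r_T(\eta)-\rho)\bigr)=e^{h\rho}.
$$
By Lemma \ref{nonsimple} this holds $\nu^+$-almost everywhere.
For every direction, the same proposition and Jensen's inequality give
$$
\sum_Tp_T\,e^{-hr_T(\eta)}\ge e^{-h\rho}.
$$
Averaging Lemma \ref{centers} over $T$ we obtain
$$
\left(e^{h\rho}+e^{-h\rho}\right)\ph(x)\le(4g-2)\,\Phi,
$$
which is the required inequality.
\end{proof}

\section{Riemannian metrics}

We need the following theorem of Schrijver \cite{Sch}.
Let $G$ be a finite graph with all degrees even, embedded in a closed orientable surface.
Then its edges can be decomposed into closed walks $c_1,\dots,c_k$ with this property: for every closed curve $c$, the least number of crossings with $G$ of a curve homotopic to $c$ which avoids the vertices equals $\sum_ji(c_j,c)$.
Here $i$ is the geometric intersection number.

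\begin{lemma}\label{approx}
For every Riemannian metric $\CG$ on $M$ and every $\eps>0$ there is a wall system $W$ with
$$
h(\CG)\sys(\CG)\le(1+\eps)^2\,h(W)\,s(W).
$$
\end{lemma}

\begin{proof}
Fix $R$ below the convexity radius.
Take a sufficiently fine geodesic triangulation of $M$ and add the shortest segments between all pairs of its vertices at distance at most $R$.
Two of these segments have connected or empty intersection, so the union is a finite graph $X$ whose faces are discs.
Let $o$ be a lift of one of the original vertices.
Divide a shortest path from $o$ to $\ga o$ into pieces of length $R/2$ and move the division points to nearby vertices.
This gives a path in the lifted graph of length at most $(1+\eps)d_\CG(o,\ga o)+O(1)$.

Subdivide each edge of $X$, of length $l$ say, into $\lceil Kl\rceil$ edges, where $K$ is so large that $\lceil Kl\rceil\le(1+\eps)Kl$ for all edges.
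Then every noncontractible closed walk has at least $K\sys(\CG)$ edges, and the combinatorial distance in the lifted graph satisfies
$$
d_X(o,\ga o)\le(1+\eps)^2K\,d_\CG(o,\ga o)+O(1).
$$
Let $G$ be the dual graph of $X$ with every edge doubled.
Schrijver's theorem decomposes it into closed walks $c_j$ with $\sum_ji(c_j,c)\ge2K\sys(\CG)$ for all noncontractible $c$.
Discard the contractible $c_j$.
Each of the others is homotopic to the $k$-th power of a primitive closed geodesic of the auxiliary hyperbolic metric, for some $k\ge1$.
Replace it by $k$ close parallel copies of that geodesic, all curves being chosen in general position.
The lifts of the resulting family $W$ are embedded and meet pairwise at most once.
The limit of $d(o,\ga^mo)/m$ is the number of lines crossing one period of the axis of $\ga$, which is $\sum_ji(c_j,\ga)$.
So $W$ is a wall system with $s(W)\ge2K\sys(\CG)$.

The lines of $W$ correspond bijectively to the lifts of the remaining $c_j$, each at uniformly bounded distance from its partner.
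These lifts are edge-disjoint.
If a line separates $o$ from $\ga o$ and is far from both, then every path from $o$ to $\ga o$ crosses its partner.
Hence $d(o,\ga o)\le2d_X(o,\ga o)+O(1)$.
As $h(\CG)$ is the growth rate of the orbit $\Ga o$ for $d_\CG$, it follows that $h(\CG)\le2K(1+\eps)^2h(W)$.
\end{proof}

\begin{example}\label{quad}
Glue opposite sides of the regular hyperbolic $4g$-gon with angles $\pi/2g$ to obtain $M$.
The segments from the center to the corners form a graph $X\subset M$ with two vertices and $4g$ edges.
Scale the metric so that the edges have length one.
No edge is a loop, so every loop in $X$ which is noncontractible in $M$ has length at least $2$.
The lift of $X$ is the graph of the regular tiling by quadrilaterals with $4g$ of them at each vertex.
The numbers $a_k$ of vertices at distance $k$ from a given one satisfy $a_1=4g$, $a_2=4g(4g-2)$ and
$$
a_{k+1}=(4g-2)a_k-a_{k-1},\qquad k\ge2,
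$$
see \cite{FP}.
So the entropy of the lifted graph is $\arccosh(2g-1)$.
\end{example}

\begin{theorem}[Optimal entropy-systole inequality]\label{main}
Every Riemannian metric $\CG$ on a closed orientable surface of genus $g\ge2$ satisfies
$$
h(\CG)\sys(\CG)\le2\arccosh(2g-1),
$$
and for every $g$ the constant is the best possible.
\end{theorem}

\begin{proof}
The inequality follows from Lemma \ref{approx} and Theorem \ref{walls}.

Let $\CG_0$ and $X$ be the scaled metric and the graph of Example \ref{quad}.
Choose a smooth function $\psi\ge0$ which vanishes exactly on $X$, and put $\CG_j=(1+j\psi)^2\CG_0$.
The edges of $X$ keep their length, so $h(\CG_j)\ge\arccosh(2g-1)$.
The systoles increase with $j$.
Suppose that they are all at most $l<2$.
By the Arzel\`a--Ascoli theorem, a subsequence of shortest noncontractible loops converges to a noncontractible loop.
By lower semicontinuity its $\CG_j$-length is at most $l$ for every $j$.
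So it lies in $X$, which is impossible.
Hence $\liminf_jh(\CG_j)\sys(\CG_j)\ge2\arccosh(2g-1)$.
\end{proof}

{\bf Remark.}
We do not decide whether the supremum is attained by a smooth metric.

\section{Geodesic currents}

We refer to \cite{Bon} for geodesic currents on $M$ and use three facts from there.
The intersection number $i$ extends to a continuous bilinear form on currents, the space of projective currents is compact, and the positive combinations of closed geodesics are dense.
A current $\alpha$ is \emph{filling} if $i(\alpha,\beta)>0$ for all currents $\beta\ne0$.
In this case let
$$
\sys(\alpha)=\inf_ci(\alpha,c),\qquad h(\alpha)=\limsup_{R\to\infty}\frac1R\log\#\{c:i(\alpha,c)\le R\},
$$
where $c$ runs through the nontrivial free homotopy classes.

\begin{theorem}
Every filling geodesic current $\alpha$ on $M$ satisfies
$$
h(\alpha)\sys(\alpha)\le2\arccosh(2g-1).
$$
\end{theorem}

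\begin{proof}
If $\alpha_j\to\alpha$, then $i(\alpha_j,c)/i(\alpha,c)\to1$ uniformly in $c$, by continuity and compactness.
The product $h\cdot\sys$ is therefore continuous at $\alpha$, and it is invariant under scaling.
So we may assume that $\alpha$ is a sum of primitive closed geodesics with integer multiplicities.
Parallel copies give a wall system $W$ with $s(W)=\sys(\alpha)$, as in Lemma \ref{approx}.
Every class $c$ has a representative $\ga\in\Ga$ whose axis passes within bounded distance of $o$, and then $d(o,\ga o)\le i(\alpha,c)+O(1)$.
Hence $h(\alpha)\le h(W)$, and Theorem \ref{walls} applies.
\end{proof}

{\bf Remark.}
By \cite[Theorem 1.1]{MZ}, the length functions attached there to a positively ratioed representation of $\Ga$ are intersection numbers with currents.
These currents are filling, since the representations are Anosov.
So the constant in \cite[Corollary 1.5]{MZ} can be taken to be $2\arccosh(2g-1)$.
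This applies in particular to Hitchin and maximal representations of any rank.

\end{document}
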